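\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\CC}{\mathcal C}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\Var}{Var}
\renewcommand{\Re}{\operatorname{Re}}

\title{Analytic capacity and the spreading of general orthogonal polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $p_n(z)=\kappa_nz^n+\cdots$ be orthonormal with respect to an arbitrary compactly supported measure $\mu$ in the plane. We show that the ratios $\kappa_n/\kappa_{n+1}$, and the spreading of the densities $|p_n|^2d\mu$, are governed by analytic capacity. Under changes of weight and addition of point masses, the smallest value of $\liminf\kappa_n/\kappa_{n+1}$ is comparable to the least analytic capacity of sets carrying nearly all of $\mu$. The two are equal when $\mu$ lives on a set of $\sigma$-finite length. For such measures we obtain a necessary and sufficient condition for Rakhmanov's theorem to hold on an arbitrary continuum, and with it an upper bound for the entropy of $p_n$. On the von Koch snowflake, Rakhmanov's theorem is true for weights positive almost everywhere with respect to Hausdorff measure, and false for weights positive almost everywhere with respect to the equilibrium measure.
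\end{abstract}

\section{Introduction}

For many solvable quantum systems, the position density of the $n$th state is a weighted square of an orthogonal polynomial. Whether highly excited states stay spread out or can localize is then a question about the asymptotics of these polynomials.

Let $\mu$ be a finite positive Borel measure with compact and infinite support in $\C$, and let $p_n(z)=\kappa_nz^n+\cdots$, $\kappa_n>0$, be its orthonormal polynomials. We write
\[
d\nu_n=|p_n|^2d\mu,\qquad a_n=a_n(\mu)=\kappa_n/\kappa_{n+1}.
\]
Since $a_n=\int(z-\zeta)p_n\overline{p_{n+1}}\,d\mu$ for every $\zeta$, the sequence $a_n$ is bounded, and
\begin{equation}\label{var}
a_n^2\le\Var\nu_n:=\min_\zeta\int|z-\zeta|^2d\nu_n(z).
\end{equation}
A second measure of spreading is the entropy $E_n=S(\nu_n,\mu)$. Here $S(\nu,\mu)=-\int\log(d\nu/d\mu)\,d\nu$ if $\nu\ll\mu$, and $S(\nu,\mu)=-\infty$ otherwise.

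Beckermann, Mart\'{\i}nez-Finkelshtein, Rakhmanov and Wielonsky \cite{BMRW} proved that $\limsup E_n\le S(\omega,\mu)+\log2-1$ for Szeg\H{o} weights on $[-1,1]$, where $\omega$ is the arcsine distribution. Entropy is a fragile quantity: on the circle it can be unbounded even in the Szeg\H{o} class \cite{DK}. The robust fact behind such bounds is Rakhmanov's theorem \cite{R}. If $\mu$ lives on an interval or a circle and $\mu'>0$ a.e., then $p_{n+1}/p_n$ converges and $\nu_n$ tends to the equilibrium measure $\omega$. This alone gives $\limsup E_n\le S(\omega,\mu)$, see \cite[Remark 2]{BMRW}. The hypothesis involves only the null sets of $\mu$. We ask which property of the null sets is responsible, for an arbitrary measure in the plane.

For $n$th root asymptotics the corresponding question is settled by the theory of Ullman and of Stahl and Totik \cite[Ch.~1]{ST}. The lower limit of $\kappa_n^{-1/n}$ is at least the least logarithmic capacity of a carrier of $\mu$, and this is sharp among measures with the same null sets. For ratios, the known general results rest on recurrence relations. On the line, $\liminf a_n>0$ whenever $\mu$ has an absolutely continuous part \cite{Do}; Denisov \cite{De} allowed mass points outside the interval in Rakhmanov's theorem; and Remling \cite{Re1,Re2} found far-reaching generalizations of both facts. For other supports, the published results known to us require a Szeg\H{o} condition and a smooth boundary \cite{W,NVY,BEZ}, concern particular area measures \cite{SS}, or hold only along subsequences \cite{Si}.

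We show that analytic capacity plays for ratios the role that logarithmic capacity plays for $n$th roots. No recurrence relation and no smoothness are needed.

Several of our tools are borrowed. The Cauchy transform identities (\ref{pq}) below are classical, and Saff and Simanek used them to study ratios \cite{Si}. Cauchy transform methods were applied to orthogonal polynomials in \cite{NVY}, and Tolsa's theorem \cite{T1} to mean polynomial approximation in \cite{ARS}. The passage to two-sided limit matrices follows \cite{Re1}. The construction of counterexamples by inserting small point masses goes back to Rakhmanov \cite{R3}.

\section{Statements of results}

The Cauchy transform of a complex measure $\tau$ is $\CC\tau(\zeta)=\int(\zeta-z)^{-1}d\tau(z)$, and $\|\tau\|$ is its total variation. For a compact set $F$, the \emph{analytic capacity} and the \emph{Cauchy capacity} are
\begin{align*}
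\gamma(F)&=\sup\{|f'(\infty)|:\ f\text{ holomorphic off }F,\ f(\infty)=0,\ |f|\le1\},\\
\gamma_c(F)&=\sup\{|\tau(F)|:\ \supp\tau\subset F,\ \|\CC\tau\|_{L^\infty(\C)}\le1\},
\end{align*}
where $f'(\infty)=\lim zf(z)$. Clearly $\gamma_c\le\gamma$. Tolsa's theorem \cite{T1} states that $\gamma\le C_0\gamma_c$ with an absolute constant $C_0$, even if only positive $\tau$ are admitted. The following facts are classical \cite{Ga,T2}: $\gamma(F)=\gamma_c(F)$ if $F$ has finite length (one-dimensional Hausdorff measure); $\gamma(F)=0$ if $F$ has zero length; $\gamma(F)=|F|/4$ if $F\subset\R$; and $\gamma(F)$ equals the logarithmic capacity $\capa F$ if $F$ is connected.

We define the analytic capacity of the measure $\mu$ by
\[
\gamma(\mu)=\lim_{\eps\to0}\ \inf\{\gamma(F):\ F\text{ compact},\ \mu(\C\setminus F)<\eps\},
\]
and $\gamma_c(\mu)$ in the same way. Both are monotone with respect to absolute continuity, so they depend only on the null sets of $\mu$. Adding point masses does not change them. We have
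\begin{equation}\label{comp}
\gamma_c(\mu)\le\gamma(\mu)\le C_0\gamma_c(\mu),
\end{equation}
and $\gamma_c(\mu)=\gamma(\mu)$ if $\mu$ is carried by a set of $\sigma$-finite length. By intersecting a sequence of compact sets, one finds for each $\eps>0$ a compact $F$ with $\mu(\C\setminus F)<\eps$ and $\gamma(F)\le\gamma(\mu)$.

Our first main result holds for all measures.

\begin{theorem}\label{t1}
For every compactly supported measure $\mu$ with infinite support,
\[
\liminf_{n\to\infty}a_n(\mu)\ge\gamma_c(\mu).
\]
\end{theorem}

For the converse, let $\mu^{\rm na}$ be the nonatomic part of $\mu$. Call a point $y$ of a set $\Sigma$ \emph{rough} if the vectors $(y'-y'')/|y'-y''|$, for distinct $y',y''\in\Sigma$ tending to $y$, have two nonparallel limit values.

\begin{theorem}\label{t2}
For every $\mu$ there are a weight $w\in L^1(\mu)$, $w>0$ $\mu$-a.e., and a finite measure $\sigma\ge0$ carried by a sequence converging to an accumulation point of $\supp\mu$, such that
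\[
\liminf_{n\to\infty}a_n(w\mu+\sigma)\le\gamma(\mu).
\]
If $\gamma(\mu)=0$, one can even have $\liminf\Var\nu_n=0$ for $w\mu+\sigma$.

If $\supp\mu^{\rm na}$ has infinitely many rough points or lies on a line, these conclusions hold with $\sigma=0$ for a residual set of nonnegative $w\in L^1(\mu)$.
\end{theorem}

Together with (\ref{var}) and (\ref{comp}), the two theorems give the following.

\begin{corollary}\label{c1}
Let $\widetilde\mu$ range over the compactly supported measures $w\mu+\sigma$ with $w>0$ $\mu$-a.e.\ and $\sigma$ purely atomic. Then
\[
\gamma(\mu)/C_0\le\inf_{\widetilde\mu}\ \liminf_{n\to\infty}a_n(\widetilde\mu)\le\gamma(\mu).
\]
If $\mu$ is carried by a set of $\sigma$-finite length, the infimum is attained and equals $\gamma(\mu)$. In all cases, the measures $\nu_n$ of some $\widetilde\mu$ have a point mass as a weak limit point if and only if $\gamma(\mu)=0$.
\end{corollary}

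\begin{remark}
On the line $\gamma(\mu)=|\{\mu'>0\}|/4$, and lower bounds of this kind are known there \cite{Do,Re2}. We do not know whether $\gamma_c(\mu)=\gamma(\mu)$ for every $\mu$. If so, the assumption of $\sigma$-finite length can be dropped in Corollaries \ref{c1} and \ref{c2}.
\end{remark}

We turn to convergence. Let $K$ be a continuum, not a point, whose complement $\Omega$ in the Riemann sphere is connected. Let $\omega$ be its equilibrium measure, and let $\Phi(z)=z/\capa K+\cdots$ map $\Omega$ conformally onto the exterior of the unit disk. We say that $\mu$ is \emph{essentially supported} on $K$ if all points of $\supp\mu\setminus K$ are isolated. In that case $\gamma(\mu)\le\capa K$.

\begin{theorem}\label{t3}
Let $\mu$ be essentially supported on $K$, and let $\gamma_c(\mu)=\capa K$. Then, as $n\to\infty$,
\begin{equation}\label{ratio}
a_n\to\capa K,\qquad \frac{p_{n+1}}{p_n}\to\Phi,\qquad \nu_n\to\omega.
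\end{equation}
The second limit is locally uniform in $\C\setminus(K\cup\supp\mu)$, and the third is weak.
\end{theorem}

Nothing is assumed about the boundary of $K$, or about the speed at which the outer mass points approach it. By Theorem \ref{t2}, the condition is the right one.

\begin{corollary}\label{c2}
Let $\lambda$ be a measure on $K$ with infinite support, carried by a set of $\sigma$-finite length. Then (\ref{ratio}) holds for every $\mu$ essentially supported on $K$ with $d\mu/d\lambda>0$ $\lambda$-a.e.\ if and only if $\gamma(\lambda)=\capa K$.
\end{corollary}

Indeed, such $\mu$ satisfy $\lambda\ll\mu$, so $\gamma_c(\mu)\ge\gamma(\lambda)$ and Theorem \ref{t3} gives sufficiency. Theorem \ref{t2}, applied to $\lambda$, gives necessity.

Since $S(\cdot,\mu)$ is weakly upper semicontinuous, the argument of \cite[Remark 2]{BMRW} now applies on any continuum.

\begin{corollary}\label{c3}
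Under the assumptions of Theorem \ref{t3}, $\limsup E_n\le S(\omega,\mu)$. In particular, $E_n\to-\infty$ unless $\mu$ satisfies the Szeg\H{o} condition $S(\omega,\mu)>-\infty$.
\end{corollary}

Equality holds for arclength on a circle, so the extra term $\log2-1$ of \cite{BMRW} has no counterpart valid for all $K$.

The condition of Theorem \ref{t3} can be verified for fractal measures as well as for the classical ones.

\begin{proposition}\label{p1}
Let $\Gamma=\supp\lambda$ be a continuum, and let $K$ be its polynomial hull. Then $\gamma_c(\lambda)=\capa K$ in each of the following cases:
\begin{enumerate}
\item[(i)] for some $1<d\le2$, $\lambda(D(z,t))$ is comparable to $t^d$ for $z\in\Gamma$, $0<t<1$;
\item[(ii)] $\lambda$ is arclength on a Lipschitz Jordan curve or a $C^2$ Jordan arc.
\end{enumerate}
\end{proposition}

Here $D(z,t)$ is the disk with center $z$ and radius $t$. One might expect the right general form of Rakhmanov's condition to be $d\mu/d\omega>0$ a.e. This is false.

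\begin{corollary}\label{c4}
Let $\Gamma$ be the von Koch snowflake curve, and let $\lambda$ be Hausdorff measure of dimension $\log4/\log3$ on $\Gamma$. Then (\ref{ratio}) holds for every $\mu$ on $\Gamma$ with $d\mu/d\lambda>0$ $\lambda$-a.e. In contrast, for a residual set of weights $w>0$ in $L^1(\omega)$, the measure $w\omega$ has $\liminf a_n=0$, and a subsequence of its $\nu_n$ tends to a point mass.
\end{corollary}

The first assertion follows from Proposition \ref{p1}(i). The second follows from Theorem \ref{t2}, because every point of $\Gamma$ is rough and $\omega$ is carried by a set of zero length \cite[Ch.~VI]{GM}.

\section{Proofs of Theorems \ref{t1} and \ref{t2}}

We begin with notation and known facts. For a polynomial $r$ and $b\in L^2(\mu)$, the polynomial
\begin{equation}\label{u}
u(x)=\int\frac{r(x)-r(z)}{x-z}\,b(z)\,d\mu(z)
\end{equation}
equals $r\,\CC(b\mu)-\CC(rb\mu)$ off $\supp\mu$. Put $q_k=\CC(\overline{p_k}\mu)=\kappa_k^{-1}\zeta^{-k-1}+\cdots$. By orthogonality,
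\begin{equation}\label{pq}
p_jq_k=\CC(p_j\overline{p_k}\mu)\quad(j\le k),\qquad p_{k+1}q_k=a_k^{-1}+\CC(p_{k+1}\overline{p_k}\mu).
\end{equation}

We identify $g\in C_c^\infty(\C)$ with the measure $g\,dx\,dy$. Let $\phi_\delta\ge0$ be a standard radial mollifier supported in $D(0,\delta)$, and let $\CC_\delta\tau=\CC(\phi_\delta*\tau)$. The kernel of $\CC_\delta$ equals $1/z$ for $|z|\ge\delta$, and its modulus never exceeds $1/|z|$. A positive measure $\rho$ has \emph{linear growth} if $\rho(D(z,t))\le Ct$ for all disks. Write $c_\rho^2(x)=\iint R(x,y,z)^{-2}d\rho(y)d\rho(z)$, where $R$ is the circumradius. The \emph{curvature} of $\rho$ is $\int c_\rho^2\,d\rho$. The first four facts below can be found in \cite{T2}.
\begin{enumerate}
\item[(a)] A finite positive measure with bounded Cauchy transform has linear growth and finite curvature.
\item[(b)] (David--L\'eger \cite{L}) If length measure on a set of finite length has finite curvature, then the set is covered, up to zero length, by countably many $C^1$ arcs.
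\item[(c)] (Tolsa; Nazarov--Treil--Volberg) If $\rho(D(z,t))\le\theta t$ for all disks and $c_\rho^2\le\theta^2$ $\rho$-a.e., then the operators $f\mapsto\CC_\delta(f\rho)$ have norm at most $C\theta$ on $L^2(\rho)$, with $C$ absolute.
\item[(d)] If $\rho$ has linear growth and these operators are uniformly bounded, then $\rho\{|\CC_\delta\tau|>t\}\le C_\rho\|\tau\|/t$ for all $\tau,\delta,t$. This applies to arclength on Lipschitz curves.
\item[(e)] Let $\Gamma$ be a $C^1$ Jordan curve. For $f\in L^1(\Gamma)$, let $P_+f$ be the interior nontangential limit of $-\CC(f\,dz)/2\pi i$, and let $P_-f=f-P_+f$. The exterior limit of $\CC(f\,dz)$ is then $2\pi iP_-f$. The operators $P_\pm$ are of weak type $(1,1)$. On $L^2$ they are bounded projections onto the Smirnov spaces $E^2$ of the interior and of the exterior (vanishing at $\infty$). The operator $P_+-P_+^*$ is compact, and so is the commutator of $P_+$ with any continuous function \cite{FJR,La}.
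\end{enumerate}

\begin{lemma}\label{l1}
There is a decomposition $\mu=\mu_0+\mu_1$ into mutually singular measures with the following properties. The measure $\mu_0$ is carried by a Borel set whose compact subsets have zero analytic capacity. For each $\eta>0$, there are finitely many disjoint compact sets, called pieces, which are $\mu_0$-null and cover all but $\eta$ of the mass of $\mu_1$. Each piece $E$ is of one of two types.
\begin{enumerate}
\item[(A)] $E$ lies on a $C^1$ Jordan curve, a fixed direction points transversally inward at all points of $E$, and $\mu|_E=v^2ds$ with $v$ positive and continuous on $E$.
\item[(B)] $\mu|_E$ has linear growth, and the operators $f\mapsto\CC_\delta(f\mu|_E)$ have norm at most $\eta$ on $L^2(\mu|_E)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The positive measures $\rho$ on $\supp\mu$ with $\|\CC\rho\|_\infty\le1$ form a convex weak-$*$ compact set $\mathcal M$. The Glicksberg--K\"onig--Seever theorem \cite[\S9.4]{Ru} gives $\mu=\mu_0+\mu_1$, where $\mu_1$ is absolutely continuous with respect to a member of $\mathcal M$, and $\mu_0$ is carried by an $F_\sigma$ set that is null for all members. (To reduce to probability measures, rescale and put the missing mass at an extra point.) By Tolsa's theorem, compact subsets of this set have zero analytic capacity.

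By (a), $\mu_1$ is carried by countably many disjoint $\mu_0$-null compact sets, on each of which the restriction $\rho$ of $\mu$ has linear growth and finite curvature. The set where $\limsup_{t\to0}\rho(D(x,t))/t>0$ is, up to a $\rho$-null set, a countable union of sets of finite length on which $\rho$ is comparable to length. By (b) and Lusin's theorem, it can be exhausted by pieces of type (A).

At almost every other point $x$, both $\sup_{t\le s}\rho(D(x,t))/t$ and $c^2_{\rho|D(x,s)}(x)$ tend to $0$ with $s$. By Egorov's theorem, these points can be exhausted by disjoint compact sets of small diameter to which (c) applies with $\theta=\eta/C$.
\end{proof}

The next lemma is the main step.

\begin{lemma}\label{l2}
Let polynomials $r_n$ and functions $b_n$ have norm at most $1$ and tend weakly to $0$ in $L^2(\mu)$. Define $u_n$ by (\ref{u}). Then there are $g_n\in C_c^\infty(\C)$ such that
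\[
\limsup\|g_n\|\le1,\qquad \CC g_n-u_n\to0\ \text{ in $\mu_1$-measure}.
\]
\end{lemma}

\begin{proof}
Fix $\eta$ and let $X$ be the union of the pieces. We write $\approx$ between sequences whose difference tends to $0$ in measure. This relation survives multiplication by $r_n$, which is bounded in $L^2(\mu)$. Let $Y$ be the complement in $\C$ of the pieces of type (A). Split the integral (\ref{u}) as $u_n=u_n^Y+\sum u_n^E$, the sum being over those pieces.

\emph{The term $u_n^Y$.} If $E$ is any piece and $\delta_n\to0$, then
\begin{equation}\label{loc}
\CC_{\delta_n}(b_n\mu|_{Y\setminus E})\approx0\quad\text{on }E.
\end{equation}
To see this, take an open set $V\supset E$. The part of the measure outside $V$ contributes a term tending to $0$ pointwise on $E$, by weak convergence. The part in $V$ has variation at most $\mu(V\setminus E)^{1/2}$, which is as small as we please, and (d) applies.

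There are no atoms in $X$. By dominated convergence we may choose $\delta_n\to0$ so fast that
\[
u_n^Y\approx r_n\CC_{\delta_n}(b_n\mu|_Y)+\CC g_n^Y\quad\text{on }X,\qquad g_n^Y:=-\phi_{\delta_n}*(r_nb_n\mu|_Y).
\]
By (\ref{loc}), the first term on the right is $\approx0$ on pieces of type (A), and is $\approx r_n\CC_{\delta_n}(b_n\mu|_E)$ on a piece $E$ of type (B). By the Cauchy--Schwarz inequality, the $L^1(\mu|_E)$ norms of the latter functions add up to at most $\eta$. Also, $\|g_n^Y\|\le\int_Y|r_nb_n|\,d\mu$.

\emph{The terms $u_n^E$.} Let $E\subset\Gamma$ be of type (A), and extend $v$ continuously to $\Gamma$. Omitting the index $n$, define $f,h\in L^2(\Gamma)$, vanishing off $E$, by $f=vr_n$ and $vh\,dz=b_n\,d\mu$ on $E$. They tend weakly to $0$, and their norms are those of $r_n$ and $b_n$ in $L^2(\mu|_E)$. Put $f_\pm=P_\pm f$ and $h_\pm=P_\pm h$. Since $P_+^*P_-=(P_+^*-P_+)P_-$ is compact, we have $\|f_+\|^2+\|f_-\|^2=\|f\|^2+o(1)$, and likewise for $h$. Hence
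\begin{equation}\label{norm}
\|f_-h_+\|_{L^1}+\|f_+h_-\|_{L^1}\le\|f\|\,\|h\|+o(1).
\end{equation}
The products $f_+h_+$ and $f_-h_-$ belong to the interior and exterior spaces $E^1$. Thus $P_+$ fixes the first and annihilates the second. Taking interior boundary values and using the compactness of the commutator with $v$, we get on $E$
\begin{align}
u_n^E&=-2\pi i\,\bigl[r_nP_+(vh)-P_+(fh)\bigr]\approx-2\pi i\,\bigl[fh_+-P_+(fh)\bigr]\notag\\
&=-2\pi i\,\bigl[P_-(f_-h_+)-P_+(f_+h_-)\bigr].\label{key}
\end{align}

Let $0\le\chi\le1$ be continuous, equal to $1$ near $E$ and to $0$ near the other pieces. Put
\[
\tau'=-\chi f_-h_+\,dz,\qquad\tau''=-\chi f_+h_-\,dz.
\]
The functions $f_\pm,h_\pm$ tend to $0$ uniformly on compact subsets of $\Gamma\setminus E$. So (\ref{key}) says that on $E$, $u_n^E$ is $\approx$ the exterior limit of $\CC\tau'$ plus the interior limit of $\CC\tau''$.

On the other pieces $\CC(b_n\mu|_E)\to0$, so there
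\[
u_n^E\approx-\CC(fh\,dz)=\CC\tau'+\CC\tau''-\CC\bigl(\chi(f_+h_++f_-h_-)\,dz\bigr).
\]
The last term tends to $0$, because the measures $f_+h_+\,dz$ and $f_-h_-\,dz$ tend to $0$ weak-$*$. Indeed, they are bounded, and the Cauchy transform of each vanishes on one side of $\Gamma$. On the other side it is a constant multiple of $\CC(f\,dz)\,\CC(h\,dz)$, which tends to $0$. Rational functions are dense in $C(\Gamma)$, so weak-$*$ convergence follows.

Now translate $\tau'$ slightly in the fixed inward direction, and $\tau''$ slightly in the opposite direction. The new supports miss $X$. As the translation shrinks, the Cauchy transforms converge a.e.\ on $E$ to the one-sided limits just described, and on the other pieces to $\CC\tau'$ and $\CC\tau''$. A sufficiently fine mollification does not change them on $X$. We obtain $g_n^E\in C_c^\infty$ with $\CC g_n^E\approx u_n^E$ on $X$, and with $\|g_n^E\|$ bounded by (\ref{norm}).

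\emph{Conclusion.} For $g_n=g_n^Y+\sum g_n^E$, the Cauchy--Schwarz inequality gives $\limsup\|g_n\|\le1$. Moreover,
\[
\limsup\mu_1\{|\CC g_n-u_n|>2\sqrt\eta\}\le\eta+\sqrt\eta.
\]
It remains to let $\eta$ tend to $0$ slowly with $n$.
\end{proof}

\begin{lemma}\label{l3}
Consider countably many polynomials $u^{(i)}$. Suppose that each is the limit in $\mu_1$-measure of a sequence $\CC g_n$, with $g_n\in C_c^\infty$ and $\limsup\|g_n\|\le a$. Then for every $\eps>0$ there is a compact $F\subset\supp\mu$ with $\mu(\C\setminus F)<\eps$ such that
\[
\Bigl|\int u^{(i)}d\tau\Bigr|\le a\quad\text{whenever }\supp\tau\subset F\text{ and }\|\CC\tau\|_\infty\le1.
\]
\end{lemma}

\begin{proof}
Pass to a.e.\ convergent subsequences. By Egorov's theorem and Lemma \ref{l1}, we can take $F=F_0\cup F_1$ with disjoint compact sets such that $\gamma(F_0)=0$ and each sequence converges uniformly on $F_1$. If $\tau$ is as stated, then $\CC(\tau|_{F_0})$ is bounded, so it vanishes off $F_0$. Since $F_0$ has zero area, $\tau|_{F_0}=0$. By Fubini's theorem,
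\[
\int u^{(i)}d\tau=\lim\int\CC g_n\,d\tau=-\lim\int g_n\,\CC\tau\,dx\,dy.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{t1}}

Take a subsequence along which $a_n\to a=\liminf a_n$. Apply Lemma \ref{l2} to $r_n=p_{n+1}$ and $b_n=\overline{p_n}$. By (\ref{pq}), $u_n=1/a_n$. So $\CC(a_ng_n)\to1$ in $\mu_1$-measure, and $\limsup\|a_ng_n\|\le a$. Lemma \ref{l3}, applied to the polynomial $1$, gives compact sets $F$ of nearly full measure with $\gamma_c(F)\le a$. Hence $\gamma_c(\mu)\le a$. \qed

\subsection{Proof of Theorem \ref{t2}}

The idea is that $a_n$ can be lowered by a change of weight unless $p_n/p_{n+1}$ is essentially bounded by $1$ off the support. In that case this ratio competes in the definition of analytic capacity. We write $k_n(\zeta)=\sum_{j\le n}|p_j(\zeta)|^2$, and recall that $1/\kappa_n$ is the least norm of a monic polynomial of degree $n$.

\begin{lemma}\label{l4}
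Let $F$ be compact with connected complement, and let $a>\gamma(F)$. There is a finite set $\mathcal Q$ of polynomials without zeros on $F$ such that, for every measure $\lambda$ on $F$ with infinite support,
\[
\min_{Q\in\mathcal Q}\ \liminf_{n\to\infty}a_n(|Q|^2\lambda)\le a.
\]
\end{lemma}

\begin{proof}
The least squared norm of a monic polynomial of degree $n$ vanishing at $\zeta$ is $\kappa_n^{-2}k_n(\zeta)/k_{n-1}(\zeta)$. Therefore, with all functions evaluated at $\zeta$,
\begin{equation}\label{chr}
\frac{a_{n-1}(|z-\zeta|^2\lambda)^2}{a_n(\lambda)^2}=\frac{k_{n+1}k_{n-1}}{k_n^2}\le1-\frac{|p_n|^2-|p_{n+1}|^2}{k_n}.
\end{equation}
Let $\zeta_1,\zeta_2,\dots$ be dense in $\C\setminus F$. We claim that there is an $m$ such that, for all $\lambda$ and all $n\ge1$ with $a_n(\lambda)\ge a$, the left side of (\ref{chr}) is at most $1-1/m$ at one of $\zeta_1,\dots,\zeta_m$.

If not, choose a counterexample $(\lambda,n)$ for each $m$. By (\ref{pq}), along a subsequence the functions $p_nq_n$, $p_nq_{n+1}$ and $p_{n+1}q_{n+1}$ converge locally uniformly off $F$. Call the limits $G_{00},G_{01},G_{11}$. At infinity, $G_{00}\sim G_{11}\sim1/\zeta$ and $G_{01}\sim a'/\zeta^2$ with $a'\ge a$. The meromorphic function $f=G_{01}/G_{11}$ thus has $f'(\infty)>\gamma(F)$, and cannot be bounded by $1$.

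Choose $\zeta_i$ at which $|f|>1$ and $G_{00}G_{11}\ne0$. At this point $|p_{n+1}/p_n|\to1/|f|<1$. By (\ref{pq}) and Bessel's inequality, $k_n|q_n|^2\le\dist(\zeta_i,F)^{-2}$. Hence
\[
|p_n|^2/k_n\ge\dist(\zeta_i,F)^2\,|p_nq_n|^2,
\]
which stays away from $0$. So the upper limit of (\ref{chr}) at $\zeta_i$ is less than $1$, a contradiction.

Since always $a_n\le\max_F|z|$, at most $d$ applications of the claim bring the ratio below $a$, with $d$ independent of $\lambda$ and $n>d$. Let $\mathcal Q$ consist of the monic polynomials of degree at most $d$ with zeros among $\zeta_1,\dots,\zeta_m$. For each $n>d$, some $Q\in\mathcal Q$ satisfies $a_{n-\deg Q}(|Q|^2\lambda)<a$, and one $Q$ serves for infinitely many $n$.
\end{proof}

Next we imitate the factor $|Q|^2$ by small point masses in a prescribed set.

\begin{lemma}\label{l5}
Let $\mu^{\rm na}\ne0$. Let $\Sigma$ be a perfect compact set with infinitely many rough points, or let $\Sigma=\supp\mu^{\rm na}$ lie on a line. For every $\eps>0$ there are $n>1/\eps$ and a measure $\widetilde\mu=\mu|_X+\sigma$, with $X$ compact and $\sigma$ finitely supported in $\Sigma$, such that
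\[
\|\widetilde\mu-\mu\|<\eps,\qquad a_n(\widetilde\mu)<\gamma(\mu)+\eps.
\]
If $\gamma(\mu)=0$, one can have $\Var\nu_n<\eps^2$ for $\widetilde\mu$.
\end{lemma}

\begin{proof}
Let $y_0$ be an accumulation point of rough points of $\Sigma$, or any point of $\Sigma$ in the case of a line. Let $y_1\in\Sigma\setminus\{y_0\}$ not be an atom of $\mu$. Choose a finite set $Z$ of atoms and a compact $F\subset\supp\mu^{\rm na}$ with
\[
\mu(F)>0,\qquad\mu(\C\setminus(F\cup Z))<\eps/2,\qquad\gamma(F)\le\gamma(\mu).
\]
We may take $F$ disjoint from the atoms, from $y_0,y_1$, and from a countable dense grid of $\mu$-null lines. Then $F$ is totally disconnected, so its complement is connected and polynomials are dense in $C(F)$. Let $D$ be an open disk about $y_0$ whose closure misses $F\cup\{y_1\}$.

Consider the functions $\log|R|$, where $R$ is rational with all its finite zeros and poles in $\Sigma\cap D$. Their closure $\mathcal G$ in $C_{\R}(F)$ is an additive group. Let $e$ be a limit of $(y'-y'')/|y'-y''|$ as $y',y''\to y\in\Sigma\cap D$ within $\Sigma$. Integer multiples of $\log|(z-y')/(z-y'')|$ then approximate every real multiple of $\Re(e/(z-y))$. So $\mathcal G$ contains the closed real span of these functions. If a real measure on $F$ annihilates them, its Cauchy transform vanishes at every rough point in $D$; in the case of a line, it vanishes on $\Sigma\cap D$. It therefore vanishes off $F$, and the measure is zero. Thus $\mathcal G=C_\R(F)$.

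Fix $a'>a>\gamma(\mu)$ and take $\mathcal Q$ from Lemma \ref{l4}. Approximate each $\log|Q|$, $Q\in\mathcal Q$, on $F$ by $\log|\widetilde Q/Q_0|$, where the polynomials $\widetilde Q$ and the common denominator $Q_0$ have their zeros in $\Sigma\cap D$. Let $Q_Z=\prod_{x\in Z}(z-x)$, and apply Lemma \ref{l4} to $|Q_0Q_Z|^2\mu|_F$. Multiplying a measure by a weight between $e^{-\theta}$ and $e^\theta$ changes each $a_n$ by a factor at most $e^\theta$. So, if the approximation is close enough, one of the $\widetilde Q$ satisfies
\[
\liminf a_n(|\widetilde QQ_Z|^2\mu|_F)<a'.
\]
As $\Sigma$ is perfect, we may move the zeros of $\widetilde Q$ slightly so that they are simple and outside $Z$. Let $\sigma$ put a positive mass at each of them, with $\|\sigma\|<\eps/4$, and let $\widetilde\mu=\mu|_{F\cup Z}+\sigma$.

Let $x_1,\dots,x_d$ be the atoms of $\widetilde\mu$, and let $Q_*=\prod(z-x_j)$. Then
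\[
\kappa_n(\widetilde\mu)^{-1}\le\kappa_{n-d}(|Q_*|^2\mu|_F)^{-1}\le(1+o(1))\,\kappa_n(\widetilde\mu)^{-1}.
\]
The first inequality is immediate from the extremal property. For the second, Runge's theorem gives polynomials $\ell_j$ with $\ell_j(x_i)=\delta_{ij}$ that are arbitrarily small on $F$. For large $n$, replace the monic orthogonal polynomial $P$ of $\widetilde\mu$ by $P-\sum P(x_j)\ell_j$, which is monic and divisible by $Q_*$. It follows that $\liminf a_n(\widetilde\mu)<a'$, which proves the first assertion.

Now let $\gamma(\mu)=0$, so that $a'$ can be arbitrarily small. The measure $\widetilde\mu$ lives on $L=F\cup Z\cup\overline D$. This set is independent of $a'$, has connected complement, and misses $y_1$. By the identity theorem and weak compactness, there are a finite set $Y\subset\Sigma\setminus L$ and $c>0$ such that $\max_Y|\CC\nu|\ge c$ for all probability measures $\nu$ on $L$.

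Let $\mathsf P_n$ be the projection of $L^2(\widetilde\mu)$ onto polynomials of degree at most $n$. The operator $(I-\mathsf P_n)z\mathsf P_n$ has rank one and norm $a_n$. Multiplication by $z$ is normal, so $\mathsf P_nz(I-\mathsf P_n)$ has the same Hilbert--Schmidt norm. Thus the commutator $[\mathsf P_n,z]$ has norm $a_n$. By (\ref{pq}), for $y\in Y$,
\[
k_n(y)^{1/2}|q_{n+1}(y)|\le\|[\mathsf P_n,(y-z)^{-1}]\|\le a_n\dist(y,L)^{-2}.
\]
Take a large $n$ with $a_n<a'$, and $y\in Y$ with $|p_{n+1}q_{n+1}|(y)\ge c$. Then $s=(k_n(y)/k_{n+1}(y))^{1/2}\le Ca'$, with $C$ independent of $a'$. Add the mass $t=(k_n(y)k_{n+1}(y))^{-1/2}$ at $y$. By Runge's theorem $k_n\to\infty$ on $Y$, so $t<\eps/4$ for large $n$. The addition replaces $k_j(y)$ by $k_j(y)/(1+tk_j(y))$. Hence the new $\nu_{n+1}$ gives $y$ the mass $(1-s)/(1+s)$, and its variance is $O(a')$.
\end{proof}

We can now finish the proof. Call a measure $N$-\emph{good} if, for some $n>N$, it satisfies $a_n<\gamma(\mu)+1/N$; when $\gamma(\mu)=0$ we require $\Var\nu_n<N^{-2}$ instead. The quantities $a_n$ and $\Var\nu_n$ are continuous functions of finitely many moments wherever they are defined. So this is a weakly open condition on measures in a fixed disk.

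Suppose that $\Sigma=\supp\mu^{\rm na}$ is nonempty and satisfies the last assumption of the theorem. Apply Lemma \ref{l5} to any $w\mu$ with $w>0$, and replace each new atom by a multiple of $\mu$ on a tiny disk. This shows that the open set of $w$ for which $w\mu$ is $N$-good is dense in the nonnegative cone of $L^1(\mu)$. The same is true if $\mu$ is purely atomic: keep $n$ atoms carrying nearly all the mass, and let the mass of one further atom $y$ tend to $0$; then $\nu_n\to\delta_y$. The condition $\mu\{w=0\}<1/N$ is also open and dense. Baire's theorem gives the last assertion.

In the remaining case, fix $x\in\supp\mu^{\rm na}$. Starting from $\mu$, apply Lemma \ref{l5} repeatedly, with $\Sigma=\overline{D(x,1/N)}$ at step $N$, and add a small multiple of $\mu$ after each step. We obtain $N$-good measures $w_N\mu+\sigma_N$ with $w_N>0$ and $\sigma_N$ finitely supported. Make the successive changes so small that the sequence converges in total variation, and that for every $N$ the limit $w\mu+\sigma$ is still $N$-good and has $\mu\{w=0\}<1/N$. This limit is the required measure. \qed

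\section{Proofs of Theorem \ref{t3} and Proposition \ref{p1}}

\subsection{Proof of Theorem \ref{t3}}

Put $c=\capa K$ and $\Psi=\Phi^{-1}$. It suffices to show that every sequence of degrees has a subsequence along which (\ref{ratio}) holds. We represent $\Phi$ by a matrix on $\ell^2(\Z)$, and show that this matrix is the shift.

\emph{Step 1: limit matrices.} By Theorem \ref{t1}, $1/a_n$ is bounded. On a large circle, $p_nq_n=\CC\nu_n$ is bounded above and below, so $p_{n+1}/p_n$ is bounded there by (\ref{pq}). Hence we may pass to a subsequence along which
\[
p_{n+j}q_{n+k}\to G_{jk}=O(\zeta^{j-k-1})\quad\text{near }\infty,\qquad j,k\in\Z.
\]
For a function $f$ meromorphic at $\infty$, define a matrix by integrating over a large circle:
\[
[f]_{kj}=\frac1{2\pi i}\oint f\,G_{jk}\,d\zeta.
\]
If $f=O(\zeta^d)$, then $[f]_{kj}=0$ for $k>j+d$. For a polynomial $T$ we have $[T]_{kj}=\lim\int Tp_{n+j}\overline{p_{n+k}}\,d\mu$, so $[1]=I$. Moreover $[fg]=[f][g]$, each entry of the product being a finite sum. To check this, expand the polynomial part of $gp_{n+j}$ in the $p_i$. The coefficients are $\frac1{2\pi i}\oint gp_{n+j}q_i\,d\zeta$, and the remainder $O(1/\zeta)$ contributes nothing against $fq_{n+k}$ for large $n$.

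Outside any neighborhood of $K$, $\mu$ consists of finitely many atoms, and $p_n\to0$ at each of them. Thus $M=[z]$ is a bounded operator on $\ell^2(\Z)$, and
\begin{equation}\label{inside}
\|T(M)\|\le\max_K|T|\quad\text{for all polynomials }T.
\end{equation}

\emph{Step 2: $U=[1/\Phi]$ is a contraction.} Let $\xi,\eta$ run over a countable dense set of finitely supported unit vectors. Apply Lemma \ref{l2} to
\[
r_n=\sum\xi_jp_{n+j},\qquad b_n=\sum\overline{\eta_kp_{n+k}}.
\]
Here $u_n$ is the polynomial part of $r_n\CC(b_n\mu)$. It converges to the polynomial part $u$ of $\sum\xi_j\overline{\eta_k}G_{jk}$, and $\int u\,d\tau=\langle[\CC\tau]\xi,\eta\rangle$. Lemma \ref{l3} gives compact sets $F_m\subset\supp\mu$ with $\mu(\C\setminus F_m)\to0$, such that $[\CC\tau]$ is a contraction whenever $\supp\tau\subset F_m$ and $\|\CC\tau\|_\infty\le1$.

Since $\gamma_c(\mu)=c$, we can choose such measures $\tau_m$ with $\tau_m(F_m)\to c$. They have no atoms, so they live on $K$. By Montel's theorem and the Schwarz lemma, $\CC\tau_m\to1/\Phi$ in $\Omega$. Hence $\|U\|\le1$.

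If $f=\sum_{l\ge0}f_l\Phi^{-l}$ is bounded in $\Omega$, then $[f]$ is the entrywise limit of $\sum f_l\rho^lU^l$ as $\rho\uparrow1$. By von Neumann's inequality the limit is also a weak operator limit, and
\begin{equation}\label{outside}
\|[f]\|\le\sup_\Omega|f|.
\end{equation}

\emph{Step 3: similarity to a unitary operator.} As $z-c\Phi$ is bounded in $\Omega$, the matrix $W=[\Phi]$ is a bounded operator, and $W=U^{-1}$. Let $|w|>1$ and $\zeta=\Psi(w)$. By (\ref{inside}) and Runge's theorem, $\|(M-\zeta)^{-1}\|\le1/\dist(\zeta,K)$. By Koebe's theorem, $(|w|-1)|\Psi'(w)|\le4\dist(\zeta,K)$. The function
\[
R(z)=\frac1{\Phi(z)-w}-\frac{\Psi'(w)}{z-\zeta}
\]
is holomorphic in $\Omega$, and is bounded by $5/(|w|-1)$ by the maximum principle. The identity $(\Phi-w)(\Psi'(w)+(z-\zeta)R)=z-\zeta$ and (\ref{outside}) now give
\[
(W-w)^{-1}=\Psi'(w)(M-\zeta)^{-1}+[R],\qquad\|(W-w)^{-1}\|\le\frac9{|w|-1}.
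\]
Consequently $\|(U-t)^{-1}\|\le9\|W\|/(1-|t|)$ for $|t|<1$. By the theorem of Gohberg and Krein \cite{GK}, a contraction whose resolvent satisfies such a bound throughout the unit disk is similar to a unitary operator. So the increasing sequence $\|W^lx\|$ is bounded by $C\|x\|$. Its limit $\|x\|_*$ is an equivalent Hilbert norm in which $W$ is unitary. In particular, $g(W)$ is defined for bounded Borel functions $g$ on the unit circle $\T$.

\emph{Step 4: $W$ is unitary in the original norm.} Put $\Delta=(W^*W-I)^{1/2}$ and
\[
\widehat x(t)=\sum_{k\in\Z}t^{-k}\Delta W^kx.
\]
Since $\|\Delta W^kx\|^2=\|W^{k+1}x\|^2-\|W^kx\|^2$, the map $x\mapsto\widehat x$ is bounded into $L^2(\T;\ell^2)$, and
\begin{equation}\label{defect}
\|x\|_*^2-\|x\|^2=\|\Pi\widehat x\|^2,
\end{equation}
where $\Pi$ is the projection onto nonpositive frequencies. This map intertwines $W$ with multiplication by $t$. Hence it sends $g(W)x$ to $g\widehat x$.

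The map $\Psi$ has nontangential limits a.e.\ on $\T$. Each boundary value is taken on a null set, and only countably many are taken more than twice \cite[Ch.~1, 2]{P}. By Egorov's theorem, almost all of $\T$ is covered by countably many compact sets $B_0$ on which $\Psi$ is injective and the convergence in the regions $|w-t|\le2(|w|-1)$, $t\in B_0$, is uniform. For such a set,
\[
J(\theta)=\Psi\bigl((1+\dist(e^{i\theta},B_0))e^{i\theta}\bigr)
\]
is a positively oriented Jordan curve. Its exterior lies in $\Omega$, so its closed interior contains $K$. Let $\psi$ map the interior conformally onto the unit disk. Then $\psi(J(\theta))=e^{i\vartheta(\theta)}$ with $\vartheta$ continuous and strictly increasing. Almost all of $B_0$ is covered by countably many compact subsets $B$ on which either $\vartheta'=0$, or $\vartheta'$ takes values in a compact subset of $(0,\infty)$.

Fix such a $B$, and let $x$ be in the range of $\chi_B(W)$. The weak limit in Step 2, applied to $z-c\Phi$, and the uniform radial convergence on $B$ show that $M=\Psi(W)$ on this range. Let $H$ be in the unit ball of the disk algebra, and suppose that $g=H(e^{i\vartheta})$ is unimodular on $B$. By Mergelyan's theorem, $H\circ\psi$ is a uniform limit of polynomials on $K$. So (\ref{inside}) gives $\|g(W)x\|\le\|x\|$, whereas $\|g(W)x\|_*=\|x\|_*$. By (\ref{defect}),
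\begin{equation}\label{test}
\|\Pi\widehat x\|\le\|\Pi(g\widehat x)\|.
\end{equation}
Note that $\widehat x$ is supported on $B$. We show that the right side can be made arbitrarily small.

If $\vartheta'=0$ on $B$, then the image of $B$ under $e^{i\vartheta}$ is a compact null set. The Rudin--Carleson theorem gives $H$ with $g(t)=t^l$ on $B$, and $\Pi(t^l\widehat x)\to0$ as $l\to\infty$.

In the other case take $H(z)=z^l$. Choose $\beta\in C_c^\infty(0,\infty)$ equal to $1$ on $\vartheta'(B)$, and write $\beta(s)=\int k(v)e^{isv}dv$. The operator $T_lf(\theta)=\int k(v)f(\theta+v/l)\,dv$ satisfies $\Pi T_l=0$. By continuity of translations in $L^2$ and dominated convergence,
\[
e^{-il\vartheta}\,T_l(e^{il\vartheta}\widehat x)=\int k(v)\,e^{il(\vartheta(\theta+v/l)-\vartheta(\theta))}\,\widehat x(\theta+v/l)\,dv\ \longrightarrow\ \beta(\vartheta')\widehat x=\widehat x
\]
in $L^2$. Hence $\Pi(e^{il\vartheta}\widehat x)\to0$.

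In both cases (\ref{test}) gives $\Delta x=0$. The range of $\chi_B(W)$ is invariant under $W^{\pm1}$, so $\widehat x=0$. For arbitrary $x$ we conclude that $\chi_B\widehat x=0$ for all our sets $B$. Thus $\widehat x=0$ and $\Delta=0$.

\emph{Step 5: conclusion.} We have $W=U^*$. Since $W_{kj}=0$ for $k>j+1$ and $U^*_{kj}=0$ for $k<j+1$, the only nonzero entries of $W$ are $W_{j+1,j}=\lim a_{n+j}/c$. These are positive and unimodular. So $a_n\to c$, and $W$ is the shift. The relations $[\Phi^l]=W^l$, $l\in\Z$, then give $G_{jk}=\Phi'\Phi^{j-k-1}$.

For $j\le k$, by (\ref{pq}) and Vitali's theorem, $p_{n+j}q_{n+k}\to G_{jk}$ locally uniformly in $\Omega\setminus\supp\mu$. Dividing $p_{n+1}q_{n+1}$ by $p_nq_{n+1}$, we obtain $p_{n+1}/p_n\to\Phi$.

Finally, let $\nu$ be a weak limit of $\nu_n$. It lives on $K$, and $\CC\nu=\Phi'/\Phi=\CC\omega$ in $\Omega$. So the potential $V^\nu(z)=\int\log|z-x|\,d\nu(x)$ equals $V^\omega$ in $\Omega$. The connected set $\Omega$ is non-thin at its boundary points, so $V^\nu=\log c$ on $\partial K$. By the maximum principle, $V^\nu\le V^\omega$ everywhere. By Green's formula,
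\[
\int|z|^2\,d(\omega-\nu)=\frac2\pi\int(V^\omega-V^\nu)\,dx\,dy.
\]
On the other hand, the column $(M_{k0})_k$ consists of the Laurent coefficients of $\Psi$. Bessel's inequality therefore gives $\int|z|^2d\nu\ge\sum_k|M_{k0}|^2=\int|z|^2d\omega$. Hence $V^\nu=V^\omega$ a.e., and $\nu=\omega$. \qed

\subsection{Proof of Proposition \ref{p1}}

Only the inequality $\gamma_c(\lambda)\ge c:=\capa K$ needs proof.

(i) For every Borel set $X$ and every $\zeta$, splitting the integral at the distance $\lambda(X)^{1/d}$ gives
\begin{equation}\label{kato}
\int_X\frac{d\lambda(z)}{|z-\zeta|}\le C\lambda(X)^{1-1/d}.
\end{equation}
So for bounded $b$ the function $\CC(b\lambda)$ is continuous, and changes little in the uniform norm when $b$ is set to zero on a set of small measure. Hence
\begin{equation}\label{test2}
|f'(\infty)|\le\gamma_c(\lambda)\|f\|_\infty
\end{equation}
for all $f=\CC(b\lambda)$.

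Let $\mathcal A$ consist of the continuous functions on the sphere that are holomorphic off $\Gamma$. We extend (\ref{test2}) to all $f\in\mathcal A$ with $f(\infty)=0$. Let $m$ be the modulus of continuity of $f$ at a small scale $\delta$. Vitushkin's localization \cite[Ch.~VIII]{G} gives $f=\sum f_j$, where $|f_j|\le Cm$, $f_j(\infty)=0$, and $f_j$ is holomorphic off $D(z_j,\delta)$. These disks are centered on $\Gamma$ and have bounded overlap. Pick $z_j'\in\Gamma$ with $|z_j'-z_j|=\delta$. Let $b_j$ be constant on each of $D(z_j,\delta/10)$ and $D(z_j',\delta/10)$, and zero elsewhere. Choose the two constants so that $\CC(b_j\lambda)$ and $f_j$ have the same first two Laurent coefficients. Then $|b_j|\le Cm\delta^{1-d}$, and by (\ref{kato}),
\[
|f_j-\CC(b_j\lambda)|\le Cm\min\bigl(1,\delta^3/|z-z_j|^3\bigr).
\]
The sum of these errors is at most $Cm$, which tends to $0$ with $\delta$. This proves (\ref{test2}) for $f$.

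We now use a theorem of Gamelin and Garnett \cite{GG}, see also \cite{B}. Suppose that $\Gamma$ is a continuum, and that for every small disk $D(z,t)$ centered on $\Gamma$ there is a continuous function bounded by $1$, holomorphic off a compact subset of $\Gamma\cap D(z,t)$, whose derivative at $\infty$ is at least $t/C$. Then every bounded holomorphic function off $\Gamma$ is a pointwise limit of functions in $\mathcal A$ with no larger norm. Here the hypothesis follows from (\ref{kato}), by taking a constant multiple of $t^{1-d}\CC(\lambda|_{D(z,t/2)})$. Apply the conclusion to $1/\Phi$, extended by zero to the bounded components of the complement. Then (\ref{test2}) gives $c\le\gamma_c(\lambda)$.

(ii) Here $\gamma_c(\lambda)=\gamma(\lambda)$. Take compact $F_k\subset\Gamma$ with $\lambda(\Gamma\setminus F_k)\to0$ and $\gamma(F_k)\le\gamma(\lambda)$. By Garabedian's duality theorem \cite{Ga}, $\gamma(F)$ is the infimum of $\|g\|$ over $g\in C_c^\infty$ with $\CC g=1$ near $F$. Choose such $g_k$ for $F_k$, with $\|g_k\|\le\gamma(\lambda)+1/k$, and put $u_k=1-\CC g_k$.

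Fix $\eps>0$. Let $O_k$ be the outer function in $\Omega$ with boundary modulus $\min(1,\eps/|u_k|)$ and $O_k(\infty)>0$. The functions $\log^+(|u_k|/\eps)$ vanish on $F_k$, and by (d) they are bounded in every $L^q(\lambda)$, $q<\infty$. For the curves and arcs in question, $d\omega/d\lambda\in L^p(\lambda)$ for some $p>1$ \cite{GM}. Hence $O_k(\infty)\to1$.

By Cauchy's formula, the function $O_k/\Phi$, extended by zero to $K$, equals $\CC\tau_k$ a.e., where $|d\tau_k|\le|O_k|\,d\lambda/\pi$. Therefore
\[
c\,O_k(\infty)=\int(u_k+\CC g_k)\,d\tau_k\le\eps\lambda(\Gamma)/\pi+\|g_k\|.
\]
Letting $k\to\infty$ and then $\eps\to0$ gives $c\le\gamma(\lambda)$. \qed

\begin{thebibliography}{99}

\bibitem{ARS} A.~Aleman, S.~Richter and C.~Sundberg. Nontangential limits in $\mathcal P^t(\mu)$-spaces and the index of invariant subspaces. \emph{Ann.\ of Math.}, 169:449--490, 2009.

\bibitem{BMRW} B.~Beckermann, A.~Mart\'{\i}nez-Finkelshtein, E.~A. Rakhmanov and F.~Wielonsky. Asymptotic upper bounds for the entropy of orthogonal polynomials in the Szeg\H{o} class. \emph{J.\ Math.\ Phys.}, 45:4239--4254, 2004.

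\bibitem{B} C.~J. Bishop. Constructing continuous functions holomorphic off a curve. \emph{J.\ Funct.\ Anal.}, 82:113--137, 1989.

\bibitem{BEZ} B.~Buchecker, B.~Eichinger and M.~Zinchenko. Asymptotics of $L^r$ extremal polynomials for $0<r\le\infty$ on $C^{1+}$ Jordan regions. arXiv:2502.17616.

\bibitem{De} S.~A. Denisov. On Rakhmanov's theorem for Jacobi matrices. \emph{Proc.\ Amer.\ Math.\ Soc.}, 132:847--852, 2004.

\bibitem{DK} S.~Denisov and S.~Kupin. On the growth of the polynomial entropy integrals for measures in the Szeg\H{o} class. \emph{Adv.\ Math.}, 241:18--32, 2013.

\bibitem{Do} J.~Dombrowski. Quasitriangular matrices. \emph{Proc.\ Amer.\ Math.\ Soc.}, 69:95--96, 1978.

\bibitem{FJR} E.~B. Fabes, M.~Jodeit and N.~M. Rivi\`ere. Potential techniques for boundary value problems on $C^1$-domains. \emph{Acta Math.}, 141:165--186, 1978.

\bibitem{G} T.~W. Gamelin. \emph{Uniform Algebras}. Prentice-Hall, 1969.

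\bibitem{GG} T.~W. Gamelin and J.~Garnett. Pointwise bounded approximation and Dirichlet algebras. \emph{J.\ Funct.\ Anal.}, 8:360--404, 1971.

\bibitem{Ga} J.~Garnett. \emph{Analytic Capacity and Measure}. Lecture Notes in Math.\ 297, Springer, 1972.

\bibitem{GM} J.~B. Garnett and D.~E. Marshall. \emph{Harmonic Measure}. Cambridge University Press, 2005.

\bibitem{GK} I.~C. Gohberg and M.~G. Krein. On a description of contraction operators similar to unitary ones. \emph{Funct.\ Anal.\ Appl.}, 1:33--52, 1967.

\bibitem{La} L.~Lanzani. Szeg\H{o} projection versus potential theory for non-smooth planar domains. \emph{Indiana Univ.\ Math.\ J.}, 48:537--555, 1999.

\bibitem{L} J.~C. L\'eger. Menger curvature and rectifiability. \emph{Ann.\ of Math.}, 149:831--869, 1999.

\bibitem{NVY} F.~Nazarov, A.~Volberg and P.~Yuditskii. Asymptotics of orthogonal polynomials via the Koosis theorem. \emph{Math.\ Res.\ Lett.}, 13:975--983, 2006.

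\bibitem{P} Ch.~Pommerenke. \emph{Boundary Behaviour of Conformal Maps}. Springer, 1992.

\bibitem{R} E.~A. Rakhmanov. On the asymptotics of the ratio of orthogonal polynomials, I and II. \emph{Math.\ USSR Sb.}, 32:199--213, 1977, and 46:105--117, 1983.

\bibitem{R3} E.~A. Rakhmanov. On Steklov's conjecture in the theory of orthogonal polynomials. \emph{Math.\ USSR Sb.}, 36:549--575, 1980.

\bibitem{Re1} C.~Remling. The absolutely continuous spectrum of Jacobi matrices. \emph{Ann.\ of Math.}, 174:125--171, 2011.

\bibitem{Re2} C.~Remling. Uniqueness of reflectionless Jacobi matrices and the Denisov--Rakhmanov theorem. arXiv:1006.2780.

\bibitem{Ru} W.~Rudin. \emph{Function Theory in the Unit Ball of $\C^n$}. Springer, 1980.

\bibitem{SS} E.~B. Saff and N.~Stylianopoulos. Asymptotics for Hessenberg matrices for the Bergman shift operator on Jordan regions. arXiv:1205.4183.

\bibitem{Si} B.~Simanek. A new approach to ratio asymptotics for orthogonal polynomials. \emph{J.\ Spectr.\ Theory}, 2:373--395, 2012.

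\bibitem{ST} H.~Stahl and V.~Totik. \emph{General Orthogonal Polynomials}. Cambridge University Press, 1992.

\bibitem{T1} X.~Tolsa. Painlev\'e's problem and the semiadditivity of analytic capacity. \emph{Acta Math.}, 190:105--149, 2003.

\bibitem{T2} X.~Tolsa. \emph{Analytic Capacity, the Cauchy Transform, and Non-homogeneous Calder\'on--Zygmund Theory}. Birkh\"auser, 2014.

\bibitem{W} H.~Widom. Extremal polynomials associated with a system of curves in the complex plane. \emph{Adv.\ Math.}, 3:127--232, 1969.

\end{thebibliography}
\end{document}
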